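# Note on well-ordered choice and the Baire property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, from the consistency of ZF alone, that every set of reals can have the Baire property while every well-ordered family of non-empty sets of reals has a choice function; $\mathrm{DC}_\kappa$ can be added for any prescribed $\kappa$. We also prove that the restriction to sets of reals cannot be dropped in any symmetric extension. There, choice for all well-ordered families yields a well-orderable unbounded subset of ${}^\omega\omega$, hence a set without the Baire property and a non-Ramsey set.

## §1 Well-ordered choice and dominating reals

In ZFC the Cohen algebra is not of the form $\mathcal P(X)/I$ with $I$ an $\aleph_1$-complete ideal [GiSh 357]. The amoeba algebra is excluded in [Sh 711], by showing that dominating reals are sensitive to well-foundedness. Without choice the Cohen algebra can be such a quotient: it is $\mathcal P({}^\omega2)/\text{meagre}$ once all sets of reals have the Baire property. This is consistent with ZF+DC by [So70], and without an inaccessible by [Sh 176].

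So one wants to know how much choice the Baire property tolerates. Measurability tolerates very little: DC and an $\omega_1$-sequence of distinct reals give a non-measurable set [Sh 176]. For category, Woodin asked about $\mathrm{DC}_{\omega_1}$. A consistency proof was claimed in [JuSh 446] and retracted in 2020, and [GHS] lists the question as open. For other ideals, closed under unions of $\aleph_1$ sets, see [Sh 1257]. In Truss's model [Tr74] well-ordered families have choice functions and satisfy the Baire category theorem (see [Ch26]), but the Baire property fails. Here we treat well-ordered families of arbitrary length.

**1.1 Definition.** 1) BP says that every set of reals has the Baire property.

2) $\mathrm{AC}_{\rm WO}$ says that every family of non-empty sets indexed by an ordinal has a choice function. $\mathrm{AC}_{\rm WO}(\mathbb R)$ says this for families of sets of reals.

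3) SVC says that there is a set $S$ such that every non-empty set is an image of $S\times\lambda$ for some ordinal $\lambda$. By [Bl79] it holds in every symmetric extension of a model of ZFC by a set forcing. It also holds in $L(\mathbb R)$.

**1.2 Theorem.** *Let $\kappa$ be an infinite cardinal in $\mathbf V\models\mathrm{ZFC}$. Some c.c.c. extension $\mathbf V[G]$ has a symmetric submodel $\mathbf N$, closed under $\kappa$-sequences, such that*
$$\mathbf N\models \mathrm{ZF}+\mathrm{AC}_{\rm WO}(\mathbb R)+\mathrm{DC}_\kappa+\mathrm{BP}.$$

**1.3 Theorem** (ZF+SVC). *If $\mathrm{AC}_{\rm WO}$ holds, then some well-orderable subset of ${}^\omega\omega$ is $\le^*$-unbounded. Hence BP fails and there is a non-Ramsey set.*

We do not know whether SVC can be omitted from 1.3. That theorem follows from 1.5 and 1.6 below, and 1.2 occupies §2–§4.

The first claim is a form of the known fact that dominating reals cannot be iterated along an ill-founded order. This is due to Hjorth (see [Za08]); compare [Sh 711, §1].

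**1.4 Claim** (ZF). *There is no sequence $\langle d_n:n<\omega\rangle$ in ${}^\omega\omega$ such that, with $x_n=\langle d_m:m\ge n\rangle$, each $d_n$ dominates the leftmost branch of every ill-founded tree recursive in $x_{n+1}$.*

*Proof.* Given such a sequence, a tree recursive in $x_{n+1}$ is ill-founded iff, for some $k$, it has a branch bounded everywhere by $d_n+k$. By König's lemma this is arithmetical in $x_n$. So the sum of all well-founded trees recursive in $x_{n+1}$ is a well-founded tree arithmetical in $x_n$. Its rank is at least $\omega_1^{x_{n+1}}$. By Spector's theorem [Sa90], a well-founded tree hyperarithmetical in $x$ has rank $<\omega_1^x$. Thus $\omega_1^{x_{n+1}}<\omega_1^{x_n}$ for all $n$, which is impossible. $\square_{1.4}$

**1.5 Claim.** *SVC and $\mathrm{AC}_{\rm WO}$ imply that some well-orderable subset of ${}^\omega\omega$ is unbounded.*

*Proof.* Let $S$ witness SVC. Take a limit ordinal $\gamma>\omega$ with $S\in V_\gamma$, and a surjection $\pi:S\times\lambda\to V_\gamma$. For $s\in S$ let $D_s$ be the set of members of $V_\gamma$ that are ordinal definable from $\pi$ and $s$. Then $D_s$ has a well-ordering uniformly definable from $\pi,s$. Also $V_\gamma=\bigcup_s D_s$, and $t\in S\cap D_s$ implies $D_t\subseteq D_s$.

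Call $s$ *universal* if $D_s$ meets every non-empty subset of $S$ that is ordinal definable from $\pi$.

$(*)_1$ There is a universal $s$.

[Why? These subsets of $S$ form a well-orderable family. A choice function for it belongs to $V_\gamma$, hence to some $D_s$.]

Assume toward contradiction that every $D_s\cap{}^\omega\omega$ is bounded.

$(*)_2$ If $s$ is universal, then $D_s$ contains a universal $s'$ and a function $d$ dominating $D_{s'}\cap{}^\omega\omega$.

[Why? Let $U$ be the set of $t\in S$ such that $D_t$ contains such a pair $(s',d)$. By $(*)_1$ and the assumption, such a pair exists. It lies in $V_\gamma$, so $U\neq\emptyset$. As $U$ is definable from $\pi$, there is $t\in U\cap D_s$, and $D_t\subseteq D_s$.]

Start with a universal $s_0$, and let $(s_{n+1},d_n)$ be the least pair in $D_{s_n}$ given by $(*)_2$. Then $\langle d_m:m\ge n\rangle$ is definable from $\pi,s_n$. So $d_n$ dominates every function definable from $\langle d_m:m>n\rangle$, contradicting 1.4. $\square_{1.5}$

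**1.6 Claim.** *Assume countable choice, and that some well-orderable subset of ${}^\omega\omega$ is unbounded. Then*

1) *BP fails;*

2) *there is a non-Ramsey set.*

*Proof.* Let $\langle f_\xi:\xi<\lambda\rangle$ be an unbounded sequence of increasing functions, with $\lambda$ minimal.

1) This combines classical arguments of Miller [Mi81] and Kuratowski. Each $K_\xi=\{x:x\le^*f_\xi\}$ is meagre, and we first show that their union is not.

Let $O_n$ be decreasing dense open sets. Choose $0=k_0<k_1<\dots$ and $t_n:[k_n,k_{n+1})\to k_{n+1}$ such that $[s^\frown t_n]\subseteq O_n$ for all $s:k_n\to k_n$. By unboundedness, some $f_\xi$ satisfies $f_\xi(k_n)\ge k_{n+1}$ for infinitely many $n$. Let $x$ agree with $t_n$ for these $n$ and be $0$ elsewhere. Then $x\in K_\xi\cap\bigcap_nO_n$.

Let $\mu$ be least such that $Y=\bigcup_{\xi<\mu}K_\xi$ is non-meagre. For $x\in Y$ let $\xi(x)$ be the least $\xi$ with $x\in K_\xi$. The set $E=\{(x,y)\in Y^2:\xi(x)\le\xi(y)\}$ has meagre horizontal sections. Under BP, the Kuratowski–Ulam theorem makes $E$ meagre, and likewise its transpose. So $Y^2$ is meagre, hence so is $Y$, a contradiction.

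2) For infinite $y\subseteq\omega$, let $\alpha(y)$ be the least $\xi$ such that $b\le f_\xi(a)$ for infinitely many pairs $a<b$ of consecutive members of $y$. It exists by unboundedness, and it is unaffected by finite changes of $y$. Let $y'$ consist of every second member of $y$, starting with the first. Put $Z=\{y:\alpha(y)<\alpha(y')\}$.

Let $x=\{x(0)<x(1)<\dots\}$ be given, and let $\xi=\alpha(x)$. Take $g$ dominating all $f_\zeta$, $\zeta\le\xi$. Choose $a_0<b_0<a_1<b_1<\dots$ in $x$ with $b_i\le f_\xi(a_i)$ and $g(a_i)<a_{i+1}$. The set of these numbers is in $Z$.

Next let $y_k=\{x(2^n+j2^{n-k}):n\ge k,\ j<2^k\}$. Then $y_{k+1}'=^*y_k$. If every $y_k$ were in $Z$, the ordinals $\alpha(y_k)$ would decrease strictly. So $[x]^\omega$ meets both $Z$ and its complement. $\square_{1.6}$

## §2 Frames and trackings

From now on we work in ZFC. Solovay's argument for BP needs automorphisms that move one Cohen real over an initial segment of the forcing to another. As in [Sh 176, §7] we produce them by amalgamation, and the difficulty is the c.c.c. There it comes from sweetness, which approximates conditions by countably many types (see also [St85]). That is not available in a long iteration.

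We keep from sweetness only the convergence property of Hechler conditions (2.6). Countability is replaced by automorphisms which move a condition to other, identical, coordinates.

**2.1 Notation.** Algebras are complete Boolean algebras, and subalgebras and embeddings are complete. Smaller elements are stronger, and $G$ denotes the generic filter. For a subalgebra $A$ we let $\pi_A(p)=\inf\{a\in A:p\le a\}$. "Almost all" means all but finitely many.

**2.2 Definition.** 1) By recursion on rank, a *frame* is a pair $\mathfrak P=(P,\mathcal S)$, where $P$ is an algebra and $\mathcal S$ is a set of frames $(B,\mathcal T)$ with $B$ a subalgebra of $P$ and $\mathcal T\subseteq\mathcal S$. The members of $\mathcal S$ are the *parts* of $\mathfrak P$. Write $\mathfrak B\le\mathfrak P$ if $\mathfrak B\in\mathcal S$ or $\mathfrak B=\mathfrak P$. We always demand $\mathbf 2\le\mathfrak P$, where $\mathbf 2=(\{0,1\},\emptyset)$. The algebras of $\mathfrak P,\mathfrak Q,\mathfrak A,\mathfrak B$ are $P,Q,A,B$.

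2) An embedding $e$ of $P$ carries $\mathfrak P$ to the frame $e[\mathfrak P]=(e[P],\{e[\mathfrak B]:\mathfrak B\in\mathcal S\})$. $\operatorname{Aut}(\mathfrak P)$ is the group of automorphisms $\gamma$ of $P$ with $\gamma[\mathfrak P]=\mathfrak P$.

3) For countable $M\prec(H(\chi),\in)$ with $\mathfrak P\in M$, let $\operatorname{Aut}_M(\mathfrak P)$ consist of those $\gamma\in\operatorname{Aut}(\mathfrak P)$ which fix $P\cap M$ pointwise and satisfy $\gamma[\mathfrak B]=\mathfrak B$ for all $\mathfrak B\in\mathcal S\cap M$.

**2.3 Definition.** A *probe* consists of a countable $N\prec(H(\chi),\in)$ and ordinals $i_l<\omega_1$ $(l<\omega)$ as follows. Put $\delta=N\cap\omega_1$ and
$$M=\{f(\delta):f\in N\text{ is a function on }\omega_1\},$$
so $N\subseteq M\prec H(\chi)$. For every such $f$ we demand:

$(\alpha)$ if $f(\delta)\in N$, then $f(i_l)=f(\delta)$ for almost all $l$;

$(\beta)$ if $f(\delta)\notin N$, then $f(i_l)\notin M$ for almost all $l$.

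By $(\alpha)$, a statement about $\delta$ with parameters in $N$ that holds in $H(\chi)$ holds of almost all $i_l$. By $(\beta)$, almost all $i_l$ are outside $M$.

Every $N$ is part of a probe. [Why? Let $\delta\in A\subseteq\omega_1$ with $A\in N$, and let $f_1,\dots,f_k\in N$ satisfy $f_j(\delta)\notin N$. By diagonalization, it suffices to find $i\in A$ with all $f_j(i)\notin M$. If there is none, then some countable set $Y$ satisfies $(\forall i\in A)(\exists j)\,f_j(i)\in Y$. We can take $Y\in N$. Then $Y\subseteq N$, and $i=\delta$ gives a contradiction.]

**2.4 Definition.** 1) Given a probe with $\mathfrak P\in N$, a *tracking* of $\mathfrak P$ is a sequence $\langle\dot\gamma_l:l<\omega\rangle$ of $P$-names for members of the ground model group $\operatorname{Aut}_M(\mathfrak P)$ such that:

(a) for every $f:\omega_1\to P$ in $N$, it is forced that if $f(\delta)\in G$ then $\dot\gamma_l(f(i_l))\in G$ for almost all $l$;

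(b) for every part $\mathfrak B\in N$ and almost all $l$, $\dot\gamma_l{\restriction}B$ is a $B$-name, that is, all the values $[\![\dot\gamma_l{\restriction}B=\beta]\!]$ lie in $B$.

Finitely many terms do not matter here. So a tracking of $\mathfrak P$ restricts to a tracking of each part in $N$. It *extends* a tracking $\langle\dot\beta_l\rangle$ of $\mathfrak B$ if $\Vdash\dot\gamma_l{\restriction}B=\dot\beta_l$ for almost all $l$.

2) $\mathfrak P$ is *good* if $P$ is c.c.c. and, for every large enough regular $\chi$, there is a *witness* $z\in H(\chi)$ such that:

(E1) if $M\prec H(\chi)$ is countable, $\mathfrak B\le\mathfrak P$ and $z,\mathfrak B,\mathfrak P\in M$, then every member of $\operatorname{Aut}_M(\mathfrak B)$ extends to a member of $\operatorname{Aut}_M(\mathfrak P)$;

(E2) for every probe and $\mathfrak B\le\mathfrak P$ with $z,\mathfrak B,\mathfrak P\in N$, every tracking of $\mathfrak B$ extends to a tracking of $\mathfrak P$.

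By (E1), in (E2) we can get agreement for all $l$. The frame $\mathbf 2$ is good, with the identity as tracking. Hence every good frame has a tracking.

In the proofs below, $M$ and $N$ always contain the frames under construction, together with a function giving witnesses for the good frames they are built from. These objects form the new witness.

**2.5 Claim.** *Let $P$ be c.c.c. and let $D\subseteq P\setminus\{0\}$ be dense.*

1) *If $D\in M$, then an automorphism fixing $D\cap M$ pointwise fixes $P\cap M$ pointwise.*

2) *Let $D\in N$, and let $\dot\gamma_l$ be names for members of $\operatorname{Aut}_M(\mathfrak P)$ satisfying 2.4(b). Let $\Sigma$ be a subgroup of $\operatorname{Aut}_M(\mathfrak P)$ whose members are the identity on every part in $N$. Assume:*

$\boxtimes$ *for every $f:\omega_1\to D$ in $N$, it is forced that if $f(\delta)\in G$, then for almost all $l$ there is $\sigma\in\Sigma$ with $\dot\gamma_l\sigma(f(i_l))\in G$.*

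*Then there are names $\dot\sigma_l$ for members of $\Sigma$ such that $\langle\dot\gamma_l\dot\sigma_l\rangle$ is a tracking. In particular, it suffices to check 2.4(a) for functions into $D$.*

*Proof.* 1) Every $p\in P\cap M$ is the join of a countable subset of $D$ which belongs to $M$, and so is included in $M$.

2) First, $\boxtimes$ holds for all $f:\omega_1\to P$ in $N$. Indeed, if $f(\delta)\in G$, then as in (1) some member of $D\cap M\cap G$ is below $f(\delta)$. It has the form $g(\delta)$ with $g:\omega_1\to D$ in $N$, and $g(i_l)\le f(i_l)$ for almost all $l$.

List the functions $\omega_1\to P$ in $N$ as $f_0,f_1,\dots$. In $\mathbf V[G]$ put
$$g_n(i)=\bigwedge\{f_j(i):j<n,\ f_j(\delta)\in G\}.$$
Then $g_n\in N$ and $g_n(\delta)\in G$. Let $n(l)$ be the largest $n\le l$ for which some $\sigma\in\Sigma$ has $\gamma_l\sigma(g_n(i_l))\in G$, and let $\sigma_l$ be such a $\sigma$. By $\boxtimes$ we have $n(l)\to\infty$, which gives (a). The restrictions to parts in $N$ are unchanged, which gives (b). $\square_{2.5}$

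Let $\mathbb D$ be Hechler forcing, with generic real $d$. The frame $\mathfrak P*\mathbb D$ consists of the completion of $P*\dot{\mathbb D}$, with set of parts $\mathcal S\cup\{\mathfrak P\}$.

**2.6 Claim.** *If $\mathfrak P$ is good, then so is $\mathfrak P*\mathbb D$.*

*Proof.* The c.c.c. is clear. The elements
$$[p,s,\dot g]=p\wedge[\![s\subseteq d\text{ and }(\forall n\ge|s|)\ d(n)\ge\dot g(n)]\!],$$
with $p\in P\setminus\{0\}$ and $\dot g$ a $P$-name, form a dense set $D$. Each $\gamma\in\operatorname{Aut}(\mathfrak P)$ extends by $\hat\gamma[p,s,\dot g]=[\gamma p,s,\gamma\dot g]$. By 2.5(1), $\gamma\in\operatorname{Aut}_M(\mathfrak P)$ implies $\hat\gamma\in\operatorname{Aut}_M(\mathfrak P*\mathbb D)$. This gives (E1).

For (E2) it suffices to show that if $\langle\dot\gamma_l\rangle$ is a tracking of $\mathfrak P$, then the extensions $\hat\gamma_l$ form a tracking. Clause (b) is clear.

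For (a), let $f(i)=[p(i),s(i),\dot g(i)]$, with all functions in $N$, and let $f(\delta)\in G$. For almost all $l$ we have $s(i_l)=s(\delta)=:s$ and $\gamma_l(p(i_l))\in G$. Let $g$ and $g_l$ be the values of the names $\dot g(\delta)$ and $\gamma_l\dot g(i_l)$. Applying (a) to the functions $i\mapsto[\![\dot g(i)(n)=k]\!]$, we see that $g_l\to g$ pointwise.

The sequence $\langle g_l\rangle$ lies in $\mathbf V[G\cap P]$, so $d$ dominates the finite-valued function $\sup_lg_l$. At each of the finitely many exceptional $n\ge|s|$, almost all $l$ satisfy $g_l(n)=g(n)\le d(n)$. So for almost all $l$ we have $d(n)\ge g_l(n)$ for all $n\ge|s|$, and therefore $\hat\gamma_l(f(i_l))\in G$. $\square_{2.6}$

## §3 Amalgamation and limits

**3.1 Definition.** Let $\mathfrak P$ be good.

1) A *gluing* over $\mathfrak P$ is a triple $x=(\mathfrak Q_x,\mathfrak A_x,e_x)$ such that:

(a) $\mathfrak Q_x$ is good and $\mathfrak A_x\le\mathfrak Q_x$;

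(b) $e_x$ embeds a subalgebra $\hat A_x$ of $Q_x$ into $P$, where $\hat A_x$ is completely generated by $A_x$ and countably many further elements;

(c) $e_x[\mathfrak A_x]\le\mathfrak P$.

For $\gamma\in\operatorname{Aut}(\mathfrak P)$ let $\gamma x=(\mathfrak Q_x,\mathfrak A_x,\gamma e_x)$.

2) Let $X$ be a set of gluings closed under $\operatorname{Aut}(\mathfrak P)$. For $t=(x,n)\in X\times\omega$, write $\mathfrak Q_t,e_t,\dots$ for $\mathfrak Q_x,e_x,\dots$. The algebra $P^X$ forces with $P$ and then with the finite support product of the quotients $Q_t/e_t^{-1}[G]$, for $t\in X\times\omega$.

So $P$ is a subalgebra of $P^X$, and there are embeddings $k_t:Q_t\to P^X$ extending $e_t$. As usual for free amalgams:

$\otimes_1$ the non-zero elements $r=p\wedge\bigwedge_{t\in F}k_t(q_t)$, with $p\in P$, $F$ finite and $q_t\in Q_t$, form a dense set $D$;

$\otimes_2$ for $r$ of this form, $\pi_P(r)=p\wedge\bigwedge_{t\in F}e_t(\pi_{\hat A_t}(q_t))$.

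3) The parts of the frame $\mathfrak P^X$ are all $\mathfrak B\le\mathfrak P$, and all $k_t[\mathfrak B]$ with $\mathfrak B\le\mathfrak Q_t$.

**3.2 Observation.** 1) *Let $\gamma\in\operatorname{Aut}(\mathfrak P)$, let $\rho$ be a permutation of $X\times\omega$, and let $\tau_t\in\operatorname{Aut}(\mathfrak Q_t)$. Assume $\mathfrak Q_{\rho(t)}=\mathfrak Q_t$ and $e_{\rho(t)}\tau_t=\gamma e_t$ for all $t$ (so $\tau_t[\hat A_t]=\hat A_{\rho(t)}$). Then $\gamma$ extends to $\gamma^+\in\operatorname{Aut}(\mathfrak P^X)$ with $\gamma^+k_t=k_{\rho(t)}\tau_t$.*

2) *Every $\gamma\in\operatorname{Aut}(\mathfrak P)$ extends to $\mathfrak P^X$.*

3) *For $Y\subseteq X$, let $\Sigma_Y$ be the group obtained from (1) with $\gamma$ and all $\tau_t$ the identity, where $\rho$ permutes each $\{x\}\times\omega$ with $x\in Y$ and fixes the rest. If $r\in D$ uses only indices in $Y\times\omega$, then $\bigvee_{\sigma\in\Sigma_Y}\sigma(r)=\pi_P(r)$.*

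4) *Let $\gamma\in\operatorname{Aut}_M(\mathfrak P)$. For each $t\in(X\times\omega)\cap M$ there is $\tau_t\in\operatorname{Aut}_M(\mathfrak Q_t)$ with $e_t\tau_t=\gamma e_t$ on $A_t$. For any choice of such $\tau_t$, there is $\gamma^+\in\operatorname{Aut}(\mathfrak P^X)$ extending $\gamma$ with $\gamma^+k_t=k_t\tau_t$ for all $t\in M$. This $\gamma^+$ fixes $D\cap M$ pointwise and preserves every part in $M$.*

*Proof.* 1) By $\otimes_1$ and $\otimes_2$.

2) Take $\rho(x,n)=(\gamma x,n)$ and $\tau_t=\mathrm{id}$.

3) Let $r'\in D$ be below $\pi_P(r)$. Choose $\sigma\in\Sigma_Y$ moving the indices of $r$ off those of $r'$. Then $\sigma(r)\wedge r'\neq0$ by $\otimes_2$.

4) As $e_t[\mathfrak A_t]\in M$, the map $e_t^{-1}\gamma e_t{\restriction}A_t$ belongs to $\operatorname{Aut}_M(\mathfrak A_t)$. So $\tau_t$ exists by (E1) for $\mathfrak Q_t$.

The countably many further generators of $\hat A_t$ can be taken in $M$. Then $\tau_t$ fixes them and $\gamma$ fixes their $e_t$-images. Hence $\tau_t[\hat A_t]=\hat A_t$, and $e_t\tau_t=\gamma e_t$ on all of $\hat A_t$.

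If $x$ and $\gamma x$ are both in $M$, then $e_x$ and $\gamma e_x$ belong to $M$ and agree on $\hat A_x\cap M$, so $\gamma x=x$. Thus, if $x\in X\cap M$ is moved by $\gamma$, both $\gamma x$ and $\gamma^{-1}x$ lie outside $M$. Now apply (1) with the following data:

- for $x\in M$, let $\rho(x,n)=(x,n)$, with the given $\tau_{(x,n)}$;
- for $x\in M$ moved by $\gamma$, let $\rho(\gamma^{-1}x,n)=(\gamma x,n)$, with the automorphism $\tau_{(x,n)}^{-1}$;
- for all other $y$, let $\rho(y,n)=(\gamma y,n)$, with the identity.

The last assertion holds because members of $D\cap M$, and parts in $M$, have representations in $M$. $\square_{3.2}$

**3.3 Claim.** *$\mathfrak P^X$ is good.*

*Proof.* Fix a probe and a tracking $\langle\dot\gamma_l\rangle$ of $\mathfrak P$. For $t\in(X\times\omega)\cap N$, restrict this tracking to $e_t[\mathfrak A_t]$ and transfer it by $e_t^{-1}$ to $\mathfrak A_t$. Let $\langle\dot\tau^t_l\rangle$ be any tracking of $\mathfrak Q_t$ extending the result; there is one by (E2). We read $\dot\tau^t_l$ as a $P^X$-name through $k_t$.

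Choose numbers $l_t$, with $t\mapsto l_t$ finite-to-one, such that
$$l\ge l_t\ \Rightarrow\ \Vdash\text{“}e_t\dot\tau^t_l=\dot\gamma_le_t\text{ on }A_t\text{”}.$$
For each $l$, the names $\dot\gamma_l$ and $\dot\tau_l^t$ (for $l_t\le l$) describe a finite tuple of ground model objects. In $\mathbf V$, apply 3.2(4) to each possible tuple, choosing the remaining $\tau_t$ arbitrarily. This gives names $\dot\gamma_l^+$ for ground model automorphisms of $\mathfrak P^X$.

Every part in $N$ is $\le\mathfrak P$, or is $\le k_t[\mathfrak Q_t]$ with $t\in N$. So the names $\dot\gamma_l^+$ satisfy 2.4(b).

Let $\Sigma=\Sigma_{X\setminus M}$. Its members fix $D\cap M$ pointwise and are the identity on every part in $M$.

$(*)_1$ The names $\dot\gamma^+_l$ and the group $\Sigma$ satisfy $\boxtimes$ of 2.5.

[Why? Let $f:\omega_1\to D$ be in $N$, with $f(\delta)\in G$. For $i=\delta$ and for almost all $i=i_l$ write
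$$f(i)=p(i)\wedge\bigwedge_{j<m}k_{t_j(i)}(q_j(i)),\qquad p(i)=\pi_P(f(i)),$$
where the functions $p,t_j,q_j$ are in $N$. Call $j$ *inner* if $t_j(\delta)\in N$, and *outer* otherwise. By 2.3, for almost all $l$, $t_j(i_l)=t_j(\delta)$ for inner $j$ and $t_j(i_l)\notin M$ for outer $j$.

Let $a_l$ be the meet of $p(i_l)$ and the inner factors of $f(i_l)$. Apply 2.4(a) to the tracking of $\mathfrak P$ and to those of the $\mathfrak Q_{t_j(\delta)}$ for inner $j$. We get $\gamma_l^+(a_l)\in G$ for almost all $l$.

Members of $\Sigma$ fix $a_l$. So 3.2(3), applied to the meet of $p(i_l)$ and the outer factors, gives $\bigvee_{\sigma\in\Sigma}\sigma(f(i_l))=a_l$. Since $\gamma_l^+\in\mathbf V$, genericity yields $\sigma\in\Sigma$ with $\gamma_l^+\sigma(f(i_l))\in G$.]

$(*)_2$ $P^X$ is c.c.c.

[Why? Given $f:\omega_1\to D$, take a probe with $f\in N$ and a generic $G$ containing $f(\delta)$. By $(*)_1$ there are $i_l\ne\delta$ and a ground model automorphism $\gamma=\gamma_l^+\sigma$ with $\gamma(f(i_l))\wedge f(\delta)\neq0$. But $f(\delta)\in D\cap M$ is fixed by $\gamma$. Hence $f(i_l)\wedge f(\delta)\ne0$.]

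Now 2.5(1) shows that $\Sigma$, and all automorphisms from 3.2(4), are contained in $\operatorname{Aut}_M(\mathfrak P^X)$. So 2.5(2) turns $\langle\dot\gamma_l^+\rangle$ into a tracking of $\mathfrak P^X$. It extends the given tracking of $\mathfrak P$ and the chosen trackings of the $k_t[\mathfrak Q_t]$, $t\in N$.

This proves (E2) for $\mathfrak B\le\mathfrak P$: first extend from $\mathfrak B$ to $\mathfrak P$. Suppose instead that $\mathfrak B\le k_t[\mathfrak Q_t]$ with $t\in N$. Extend to a tracking of $\mathfrak Q_t$, restrict it to $\mathfrak A_t$, transfer by $e_t$, and extend to $\mathfrak P$. Then run the construction, using this tracking of $\mathfrak Q_t$ at the index $t$.

The same two cases, with 3.2(4) in place of the construction, prove (E1). $\square_{3.3}$

**3.4 Definition.** We define frames $\mathfrak P_\alpha$ for all ordinals $\alpha$.

(a) $\mathfrak P_0=\mathbf 2$.

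(b) $\mathfrak P_{\alpha+1}=\mathfrak P_\alpha^{X}$, where $X$ is the set of all gluings $x$ over $\mathfrak P_\alpha$ with $\mathfrak Q_x\in\{\mathfrak P_\alpha,\mathfrak P_\alpha*\mathbb D\}$.

(c) For limit $\eta$, $P_\eta$ is the completion of $\bigcup_{\alpha<\eta}P_\alpha$. The parts of $\mathfrak P_\eta$ are all $\mathfrak B$ with $\mathfrak B\le\mathfrak P_\alpha$ for some $\alpha<\eta$.

Write $\pi_\alpha$ for $\pi_{P_\alpha}$ and $G_\alpha$ for $G\cap P_\alpha$. We show in 3.6, by induction, that each frame is good, so the recursion continues. The gluing $(\mathfrak P_\alpha*\mathbb D,\mathfrak P_\alpha,\mathrm{id})$ ensures that $P_{\alpha+1}$ adds a Hechler real over $\mathbf V[G_\alpha]$.

**3.5 Claim.** *Let $\alpha\le\beta$.*

1) *Every automorphism of $\mathfrak P_\alpha$ extends to an automorphism of $\mathfrak P_\beta$ which preserves all the intermediate frames.*

2) *For $r\in P_\beta$ we have $\bigvee\{\sigma(r):\sigma\in\operatorname{Aut}(\mathfrak P_\beta),\ \sigma{\restriction}P_\alpha=\mathrm{id}\}=\pi_\alpha(r)$.*

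*Proof.* 1) Use 3.2(2) at successor steps and unions at limits.

2) Only $\ge$ needs proof, and it suffices to treat a dense set of $r$. We use induction on $\beta$. The limit case follows from (1). If $\beta=\beta'+1>\alpha$, the join is $\ge\pi_{\beta'}(r)$ by 3.2(3). It is also invariant under the group in question. Now use (1) and the induction hypothesis for $\pi_{\beta'}(r)$. $\square_{3.5}$

**3.6 Claim.** *Every $\mathfrak P_\eta$ is good.*

*Proof.* By 2.6 and 3.3, only a limit $\eta$ needs attention. Then $P_\eta$ is c.c.c., being the direct limit of a continuous chain of c.c.c. algebras [Je03].

*Proof of (E1).* A part in $M$ is $\le\mathfrak P_\alpha$ for some $\alpha\in M\cap\eta$. So we may start from $\gamma_\alpha\in\operatorname{Aut}_M(\mathfrak P_\alpha)$. We extend it successively to $\gamma_\beta\in\operatorname{Aut}(\mathfrak P_\beta)$, for $\alpha\le\beta\le\eta$, fixing $P_\beta\cap M$ pointwise and preserving each $\mathfrak B\le\mathfrak P_\beta$ that lies in $M$.

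The first level at which an element or part from $M$ appears belongs to $M$. So levels outside $M$ impose no new requirement. To pass from $\beta$ to $\beta+1$, use (E1) for $\mathfrak P_{\beta+1}$ if $\beta\in M$, and 3.2(2) otherwise. At limits take unions, using 2.5(1) when the limit is in $M$.

*Proof of (E2).* We may start from a tracking of $\mathfrak P_{\alpha_0}$, where $\alpha_0\in N\cap\eta$. Choose $\alpha_0<\alpha_1<\dots$ cofinal in $N\cap\eta$. Extend successively to trackings $\langle\dot\gamma^n_l:l<\omega\rangle$ of $\mathfrak P_{\alpha_n}$, with agreement for all $l$.

By (E1), let $\dot\gamma_l$ name a member of $\operatorname{Aut}_M(\mathfrak P_\eta)$ extending $\dot\gamma^l_l$. For $l\ge n$ it extends $\dot\gamma_l^n$. So 2.4(b) holds, and 2.4(a) holds for functions into any single $P_{\alpha_n}$.

*Case 1: $\operatorname{cf}(\eta)\ne\omega_1$.* Let $f\in N$ map $\omega_1$ into $\bigcup_{\beta<\eta}P_\beta$. Then $f(\delta)\in P_{\alpha_n}$ for some $n$. Indeed, if $\operatorname{cf}(\eta)=\omega$ the $\alpha_n$ are cofinal in $\eta$, and otherwise the range of $f$ lies in some $P_\beta$ with $\beta\in N\cap\eta$. Hence almost all $f(i_l)$ are in $P_{\alpha_n}$, and (a) holds for $f$. By 2.5(2) we are done.

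*Case 2: $\operatorname{cf}(\eta)=\omega_1$.* Now $P_\eta=\bigcup_{\beta<\eta}P_\beta$. Let $\alpha^*=\sup(M\cap\eta)<\eta$, and let
$$\Sigma=\{\sigma\in\operatorname{Aut}(\mathfrak P_\eta):\sigma{\restriction}P_{\alpha^*}=\mathrm{id}\}.$$
All elements and parts from $M$ lie within $P_{\alpha^*}$. So $\Sigma$ is as in 2.5(2), and it remains to check $\boxtimes$.

Take an increasing continuous cofinal $c:\omega_1\to\eta$ in $N$. Then $c(\delta)=\sup_n\alpha_n$. Also $c(i_l)\ge\alpha^*$ for almost all $l$, since $i_l\notin M$.

Let $f(\delta)\in G$. Then $\pi_{c(\delta)}(f(\delta))\in G\cap M$, and $\bigcup_nP_{\alpha_n}$ is dense in $P_{c(\delta)}$. By the c.c.c. there are $n$ and $a\in P_{\alpha_n}\cap M\cap G$ with $a\le\pi_{c(\delta)}(f(\delta))$. Write $a=g(\delta)$ with $g:\omega_1\to P_{\alpha_n}$ in $N$. For almost all $l$ we have $\gamma_l(g(i_l))\in G$ and, by 3.5(2),
$$g(i_l)\le\pi_{c(i_l)}(f(i_l))\le\pi_{\alpha^*}(f(i_l))=\bigvee_{\sigma\in\Sigma}\sigma(f(i_l)).$$
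So $\gamma_l\sigma(f(i_l))\in G$ for some $\sigma\in\Sigma$. $\square_{3.6}$

## §4 The model

Call a subalgebra of some $P_\beta$ *countable over $P_\alpha$* if it is completely generated by $P_\alpha$ and countably many further elements. The next claim is the source of $\mathrm{AC}_{\rm WO}(\mathbb R)$.

**4.1 Claim.** *For every $\alpha$ there is $h(\alpha)>\alpha$ such that every subalgebra countable over $P_\alpha$ embeds into $P_{h(\alpha)}$ by a map which is the identity on $P_\alpha$.*

*Proof.* By the c.c.c., such a subalgebra has cardinality at most $|P_\alpha|^{\aleph_0}$. So there are only set many isomorphism types over $P_\alpha$. Take $h(\alpha)$ above the first level at which each of them occurs. $\square_{4.1}$

Fix $\eta$ of cofinality $\kappa^+$, closed under $h$, and let $P=P_\eta=\bigcup_{\alpha<\eta}P_\alpha$. Let $\mathcal G$ be the group of automorphisms of $P$ that map $P_\beta$ onto itself for all large enough $\beta<\eta$. By 3.5(1), every automorphism of a frame $\mathfrak P_\beta$, $\beta<\eta$, extends to a member of $\mathcal G$.

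**4.2 Claim.** *Let $\alpha<\eta$, let $\hat A\subseteq P$ be countable over $P_\alpha$, and let $e:\hat A\to P$ be an embedding which is the identity on $P_\alpha$. If $p,q\in P$ and $e(\pi_{\hat A}(p))\wedge q\ne0$, then some $f\in\mathcal G$ extends $e$ and satisfies $f(p)\wedge q\neq0$.*

*Proof.* Choose $\beta\in(\alpha,\eta)$ such that $\hat A$, $e[\hat A]$, $p$ and $q$ lie within $P_\beta$. We define embeddings $f_n:P_{\beta+n}\to P_{\beta+n+1}$ with $f_n[\mathfrak P_{\beta+n}]\le\mathfrak P_{\beta+n+1}$.

Let $f_0=k_{(x,0)}$ for the gluing $x=(\mathfrak P_\beta,\mathfrak P_\alpha,e)$ over $\mathfrak P_\beta$. It extends $e$, and $f_0(p)\wedge q\ne0$ by $\otimes_2$.

Given $f_n$, let $f_{n+1}=k_{(x,0)}$ for the gluing $x=(\mathfrak P_{\beta+n+1},f_n[\mathfrak P_{\beta+n}],f_n^{-1})$ over $\mathfrak P_{\beta+n+1}$. Then $f_{n+1}f_n=\mathrm{id}$, and consequently $f_n\subseteq f_{n+2}$.

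So $\bigcup_nf_{2n}$ and $\bigcup_nf_{2n+1}$ are mutually inverse automorphisms of $\bigcup_nP_{\beta+n}$. Both send parts of $\mathfrak P_{\beta+\omega}$ to parts. The first therefore induces an automorphism of $\mathfrak P_{\beta+\omega}$, which we extend to $f\in\mathcal G$. $\square_{4.2}$

*Proof of Theorem 1.2.* Let $\operatorname{fix}(\alpha)=\{f\in\mathcal G:f{\restriction}P_\alpha=\mathrm{id}\}$. These subgroups, for $\alpha<\eta$, generate a $\kappa^+$-complete filter. It is normal, by the definition of $\mathcal G$. Let $G\subseteq P$ be generic and let $\mathbf N\models\mathrm{ZF}$ be the corresponding symmetric model [Je03]. It includes every $\mathbf V[G_\alpha]$, $\alpha<\eta$.

$(*)_1$ $\mathbf N$ is closed under $\kappa$-sequences from $\mathbf V[G]$. Hence it contains all the reals and satisfies $\mathrm{DC}_\kappa$.

[Why? Each term of such a sequence is determined by a countable antichain labelled with hereditarily symmetric names. Since $\operatorname{cf}(\eta)>\kappa$, one $\operatorname{fix}(\alpha)$ fixes all these antichains and names.]

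$(*)_2$ $\mathbf N\models\mathrm{AC}_{\rm WO}(\mathbb R)$.

[Why? Let $\dot F$ be a name, fixed by $\operatorname{fix}(\alpha)$, for a family of non-empty sets of reals indexed by an ordinal. The reals of $\mathbf V[G_{h(\alpha)}]$ are well-orderable in $\mathbf N$. So it suffices to show that each $F(\xi)$ contains one of them.

Suppose $q$ forces that $\dot F(\xi)$ is a non-empty set of reals containing none. Take $0<p\le q$ and a name $\dot x$ for a real with $p\Vdash\dot x\in\dot F(\xi)$. Let $\hat A$ be generated by $P_\alpha$, $p$, and the Boolean values describing $\dot x$. By 4.1 and 4.2, some $f\in\operatorname{fix}(\alpha)$ maps $\hat A$ into $P_{h(\alpha)}$.

Now $\pi_\alpha(f(p))=\pi_\alpha(p)$ is compatible with $q$. By 3.5(2) for $\mathfrak P_{h(\alpha)}$, there is $\sigma\in\operatorname{fix}(\alpha)$ preserving $P_{h(\alpha)}$ with $\sigma f(p)\wedge q\ne0$. But $\sigma f(p)$ forces $\sigma f(\dot x)\in\dot F(\xi)$, and $\sigma f(\dot x)$ is equivalent to a $P_{h(\alpha)}$-name. This is a contradiction.]

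$(*)_3$ For $\alpha<\eta$, the reals Cohen over $\mathbf V[G_\alpha]$ include a dense $G_\delta$ set.

[Why? This is the argument of [Tr77]. Let $c\in\mathbf V[G_{\alpha+1}]$ be Cohen over $\mathbf V[G_\alpha]$, and let $\langle c_n\rangle\in\mathbf V[G_{\alpha+1}]$ list its finite modifications. Let $d$ dominate the functions in $\mathbf V[G_{\alpha+1}]$. If $K$ is closed nowhere dense and coded in $\mathbf V[G_\alpha]$, then $[c_n{\restriction}d(n)]\cap K=\emptyset$ for almost all $n$. So $K$ misses $\bigcap_k\bigcup_{n\ge k}[c_n{\restriction}d(n)]$.]

Call a name $\dot c$ for a member of ${}^\omega2$ *free over $P_\alpha$* if it is forced to be Cohen over $\mathbf V[G_\alpha]$ and $a\wedge[\![s\subseteq\dot c]\!]\ne0$ for all non-zero $a\in P_\alpha$ and all $s\in{}^{\omega>}2$. Then $P_\alpha$ and $\dot c$ generate a canonical copy of the completion of $P_\alpha\times\text{Cohen}$. The parity of a Hechler real added at stage $\alpha$ is free over $P_\alpha$.

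$(*)_4$ Every real of $\mathbf V[G]$ which is Cohen over $\mathbf V[G_\alpha]$ is the value of a name free over $P_\alpha$.

[Why? Let $p$ force that $\dot x$ is such a real. Take $\beta\ge\alpha$ with $p\in P_\beta$, and $\dot z$ free over $P_\beta$. Let $\dot c$ be $\dot x$ on $p\wedge[\![\dot z(0)=0]\!]$, and $\langle\dot z(n+1):n<\omega\rangle$ elsewhere. Then $\dot c$ is free over $P_\alpha$, and a non-zero condition below $p$ forces $\dot c=\dot x$.]

Finally we prove BP, following [So70]. Let $\dot Y$ be a name for a subset of ${}^\omega2$, fixed by $\operatorname{fix}(\alpha)$. Take $\dot z$ free over $P_\alpha$, and let $\hat A$ be the subalgebra generated by $P_\alpha$ and $\dot z$.

The value $b=[\![\dot z\in\dot Y]\!]$ is fixed by every $f\in\mathcal G$ which is the identity on $\hat A$. If $b\notin\hat A$, then $\pi_{\hat A}(b)\wedge\neg b\ne0$, and 4.2 with $e=\mathrm{id}$ gives such an $f$ with $f(b)\wedge\neg b\neq0$. So $b\in\hat A$.

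Hence $b$ is a join of elements $a\wedge[\![s\subseteq\dot z]\!]$ with $a\in P_\alpha$. In other words, there is a $P_\alpha$-name $\dot O$ for a code of an open set such that
$$\Vdash\ \dot z\in\dot Y\leftrightarrow\dot z\in\dot O .$$
If $\dot c$ is any name free over $P_\alpha$, then by 4.2 some $f\in\operatorname{fix}(\alpha)$ carries $\dot z$ to $\dot c$. So the same equivalence is forced for $\dot c$.

By $(*)_4$, the sets $Y$ and $O$ agree on all reals Cohen over $\mathbf V[G_\alpha]$. By $(*)_3$ they agree on a dense $G_\delta$ set, whose code is in $\mathbf N$. So $Y$ has the Baire property in $\mathbf N$. $\square_{1.2}$

**4.3 Conclusion.** 1) No large cardinal is needed for $\mathrm{ZF}+\mathrm{AC}_{\rm WO}(\mathbb R)+\mathrm{DC}_\kappa+\mathrm{BP}$. The case $\kappa=\aleph_1$ includes the theory in Woodin's question.

2) $\mathrm{AC}_{\rm WO}(\mathbb R)+\mathrm{DC}_\kappa$ does not imply the Gitik–Shelah theorem: in $\mathbf N$ the quotient $\mathcal P({}^\omega2)/\text{meagre}$ is the Cohen algebra.

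3) In the ZFC model $\mathbf V[G]$, all projective sets have the Baire property and $\operatorname{add}(\text{meagre})>\kappa$.

4) No symmetric extension satisfies $\mathrm{AC}_{\rm WO}+\mathrm{BP}$, and no model of the form $L(\mathbb R)$ satisfies $\mathrm{AC}_{\rm WO}(\mathbb R)+\mathrm{BP}$.

*Proof.* Parts (1) and (2) follow from 1.2. For (3), the projective sets belong to $\mathbf N$. Any $\kappa$ codes for meagre sets lie in one $\mathbf V[G_\alpha]$, so $(*)_3$ applies.

Part (4) follows from 1.3. In $L(\mathbb R)$ every set is ordinal definable from a real, so there $\mathrm{AC}_{\rm WO}(\mathbb R)$ implies $\mathrm{AC}_{\rm WO}$. $\square_{4.3}$
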